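# Robust graph isomorphism is NP-hard: worst-case alignment via self-overlap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that nearly isomorphic graphs cannot be aligned efficiently, even very roughly, unless P = NP. For every $\delta>0$ there is a degree bound $D$ such that, for every $\eta>0$, the following task is NP-hard: given two graphs of maximum degree at most $D$, decide whether some bijection preserves a fraction $1-\eta$ of the edges, or none preserves more than a fraction $\delta$. The reduction is deterministic. Earlier hardness results in this regime relied on the hardness of random 3XOR or on the Unique Games Conjecture. Our main tool is self-overlap, which Vassaux recently used to study the alignment of random graphs. The same method shows that testing isomorphism of bounded-degree graphs requires linearly many queries, for every degree bound $d\ge3$ and even when one graph is known. This answers a question of Goldreich.

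## 1. Introduction

The **robust graph isomorphism problem** is the worst-case counterpart of graph alignment: given two graphs which become isomorphic after a small fraction of their edges are changed, can one find a bijection that preserves many edges? For graphs of bounded degree, the noiseless problem is solvable in polynomial time [13]. We show that an arbitrarily small fraction of noise makes it NP-hard to preserve even a small fraction of the edges.

### 1.1 Alignments which stay in place

Our starting point is an observation of Vassaux [19]. Suppose that an alignment of two correlated graphs misplaces some vertices. The edges it matches at those vertices are then also matched when the union graph is aligned with *itself* by a non-trivial permutation. They are therefore controlled by the **self-overlap** of the union graph. For a sparse Erdős–Rényi graph, this allows a load of about one edge per misplaced vertex, however large the (constant) average degree is.

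In [19] this proves that estimators succeed. We use it to build hard instances. Our two graphs project onto a common **base graph**, which takes the role of the union graph. The edges preserved by a bijection are then of two kinds:

- edges with an endpoint that leaves its fibre, which produce a self-overlap of the base;
- edges whose endpoints stay in their fibres, which describe a strategy in a two-prover game.

We design a base whose degree is much larger than its self-overlap, so that the first kind is negligible. Parallel repetition makes the second kind rare.

### 1.2 Relation to previous work

Arvind, Köbler, Kuhnert and Vasudev [1] proved that several optimisation versions of graph isomorphism are NP-hard to approximate. Those results do not give a constant gap for nearly isomorphic pairs. To our knowledge, the two strongest results in that regime are the following.

- O'Donnell, Wright, Wu and Zhou [16] proved hardness for the gap $1-\eta$ versus $1-\varepsilon_0$, with $\varepsilon_0$ a small absolute constant, assuming Feige's hypothesis on random 3XOR.
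- Makarychev, Manokaran and Sviridenko [14] obtained the gap $1-\varepsilon$ versus $\varepsilon$ from the Unique Games Conjecture, by a randomised reduction.

Theorem 2 gives the full gap from P ≠ NP alone. It also goes beyond [14] when that conjecture is granted: the reduction is deterministic, and the degree is bounded independently of $\eta$. Corollary 2 reaches noise levels at which unique games are easy [5].

In the bounded-degree query model [7], Goldreich [6] proved lower bounds of $\widetilde\Omega(n^{1/2})$ for testing isomorphism to a known graph and $\widetilde\Omega(n^{2/3})$ for two unknown graphs. He left the complexity of the general problem open. Goldreich and Tauber [8] showed that $\widetilde O(n^{1/2})$ queries suffice for almost all known regular graphs. We show that the worst-case answer is $\Theta(n)$ in both versions.

Several ingredients are borrowed.

- Comparing a linear system with its homogeneous version through a pair of graphs is due to Cai, Fürer and Immerman [4]. This was combined with the robust asymmetry of random hypergraphs in [16].
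- Replacing constraints by random bipartite graphs appears in [14].
- Finding small, mutually dissimilar gadgets by exhaustive search appears in work of Goldreich and Wigderson [9].
- Our query lower bound follows the local uniformity argument of Bogdanov, Obata and Trevisan [3], with pairwise independent constraints as in [2].

What we add is a bound on *all* bijections in terms of a game that admits parallel repetition (Theorem 1), together with base graphs of small enough self-overlap.

### Organisation

Section 2 defines the problems and the graphs used in our reductions. Section 3 states the main results and proves the first, and Section 4 lists consequences. Sections 5 and 6 treat the lifted value and the self-overlap. Sections 7 and 8 prove the hardness theorem and the query lower bound. Auxiliary proofs are in the appendices.

### Notation

Graphs are simple and are identified with their edge sets, so $|K|$ counts edges. We write $K[A\leftrightarrow A']$ for the set of edges between $A$ and $A'$. For a bijection $\sigma$, we set $K\wedge_\sigma K'=\sigma(K)\cap K'$. The set of points moved by a permutation $\varphi$ is $\operatorname{Der}\varphi$. All vector spaces are finite and have characteristic two.

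## 2. The model

**Definition 1.** Let $H,G$ have the same number of vertices and the same positive number of edges. We set
$$\operatorname{iso}(H,G)=\max_\sigma\frac{|H\wedge_\sigma G|}{|H|},$$
where $\sigma$ ranges over bijections $V(H)\to V(G)$. The problem $\mathrm{GapIso}(x,y)$ asks to distinguish pairs with $\operatorname{iso}\ge x$ from pairs with $\operatorname{iso}\le y$.

Adding the same number of isolated vertices to both graphs does not change $\operatorname{iso}$.

**Definition 2.** An algorithm has **query access** to a graph if it can ask, adaptively, for the $i$-th neighbour of any vertex. A **tester** for isomorphism, with degree bound $d$ and parameter $\varepsilon$, must accept isomorphic pairs and reject pairs that cannot be made isomorphic by changing $\varepsilon dn$ edges. In each case it must be correct with probability at least $2/3$.

Our hard instances come from the following objects.

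**Definition 3.** An **affine game** $\Gamma$ consists of:

- a bipartite **base graph** $B$ with sides $U,W$;
- vector spaces $L,M$;
- for each $e\in B$, a surjective linear map $\pi_e:L\to M$ and a **shift** $b_e\in M$.

A labelling $(\alpha,\xi)\in L^U\times M^W$ satisfies $e=uw$ if $\xi_w=\pi_e\alpha_u+b_e$. The largest fraction of edges satisfied by a labelling is $\operatorname{val}(\Gamma)$.

The **lifts** of $\Gamma$ are two graphs $H,G$ on $(U\times L)\sqcup(W\times M)$. For each $e=uw\in B$ and $a\in L$, the vertex $(u,a)$ is joined to $(w,\pi_ea)$ in $H$, and to $(w,\pi_ea+b_e)$ in $G$. The vertices with first coordinate $z$ form the **fibre** of $z$.

Both lifts have $|B||L|$ edges. Their maximum degree is at most
$$\Lambda(\Gamma)=|L|\cdot\max_z\deg_B(z).$$

**Proposition 1.** *The lifts satisfy $\operatorname{iso}(H,G)\ge\operatorname{val}(\Gamma)$.*

*Proof.* Given a labelling, map $(u,a)\mapsto(u,a+\alpha_u)$ and $(w,x)\mapsto(w,x+\xi_w)$. If $e=uw$ is satisfied, then $\pi_ea+\xi_w=\pi_e(a+\alpha_u)+b_e$. So every edge of $H$ over $e$ is sent to an edge of $G$. ∎

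## 3. Main results

We need two more notions. The first accounts for bijections which respect the fibres but are not translations.

**Definition 4.** The **lifted value** of $\Gamma$ is
$$\operatorname{val}^*(\Gamma)=\max_{f,g}\ \mathbb P\big(g(w,\pi_ea)=\pi_ef(u,a)+b_e\big).$$
Here $f:U\times L\to L$ and $g:W\times M\to M$ are arbitrary functions, while $e=uw\in B$ and $a\in L$ are independent and uniform.

The second is a finite, edge-counting version of the self-overlap of [19].

**Definition 5.** Let $X=\{1,\dots,N\}$ and $Y=\{N+1,\dots,2N\}$. For graphs $K,K'$ on $X\cup Y$, we set
$$\operatorname{sov}(K)=\max_\varphi\#\{p\in K:\ \varphi(p)\in K,\ p\cap\operatorname{Der}\varphi\ne\emptyset\},\qquad \operatorname{ov}(K,K')=\max_\varphi|K\wedge_\varphi K'|,$$
where $\varphi$ ranges over all permutations of $X\cup Y$. An **$(r,N)$-gadget** is a bipartite graph $K$ with sides $X,Y$ such that:

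- **(G1)** $K$ has maximum degree at most $2r^2$, and $|K|\ge r^2N/2$;
- **(G2)** $|K[A\leftrightarrow A']|\le 8r^2|A||A'|/N+r(|A|+|A'|)$ for all $A\subseteq X$ and $A'\subseteq Y$;
- **(G3)** $\operatorname{sov}(K)\le10N$.

A family of gadgets $(K_e)$ is **separated** if $\operatorname{ov}(K_e,K_{e'})\le10N$ whenever $e\ne e'$.

Given a game $\Gamma$ and gadgets $(K_e)_{e\in B}$, the **blow-up** $\Gamma[K]$ is the game with sides $U\times X$ and $W\times Y$ defined as follows. For each $e=uw\in B$ and $ij\in K_e$, it has an edge between $(u,i)$ and $(w,j)$, with map $\pi_e$ and shift $b_e$.

### 3.1 Aligning the lifts of a blow-up

**Theorem 1.** *Let $\Gamma$ be an affine game, let $\Lambda=\Lambda(\Gamma)$, and let $(K_e)_{e\in B}$ be a separated family of $(r,N)$-gadgets. Then the lifts $H,G$ of $\Gamma[K]$ have maximum degree at most $2r^2\Lambda$, and*
$$1-4\big(1-\operatorname{val}(\Gamma)\big)\ \le\ \operatorname{iso}(H,G)\ \le\ 16\operatorname{val}^*(\Gamma)+\frac{44\Lambda}{r}.$$

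The error term does not depend on the size of $B$. We give the proof now.

*Proof.* The degree bound follows from (G1). For the lower bound, give every copy $(z,i)$ the label of $z$ in an optimal labelling of $\Gamma$. Each gadget has between $r^2N/2$ and $2r^2N$ edges. The fraction of violated edges therefore grows by a factor of at most $4$, and Proposition 1 applies.

For the upper bound, write vertices as triples $(z,i,a)$, so that fibres are indexed by $(z,i)$. For $e=uw\in B$ and $a\in L$, the **tile** $H_{e,a}$ is the copy of $K_e$ in $H$ on
$$\{(u,i,a):i\in X\}\cup\{(w,j,\pi_ea):j\in Y\}.$$
The tile $G_{e,a}$ is defined in the same way, with $\pi_ea+b_e$ in place of $\pi_ea$. In each graph, the $T=|B||L|$ tiles partition the edges, and each vertex lies in at most $\Lambda$ tiles. Moreover $|H|\ge Tr^2N/2$.

Fix a bijection $\sigma$. An edge of $H$ is *preserved* if $\sigma$ sends it to an edge of $G$. A preserved edge is *anchored* if both endpoints stay in their own fibres, and *displaced* otherwise.

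**Displaced edges.** Take tiles $\tau=H_{e,a}$ and $\tau'=G_{e',a'}$, and set
$$A_{\tau,\tau'}=V(\tau)\cap\sigma^{-1}(V(\tau')).$$
We claim that at most $10r|A_{\tau,\tau'}|$ displaced edges of $\tau$ are sent into $\tau'$. All such edges lie inside $A=A_{\tau,\tau'}$.

If $|A|\le N/r$, then by (G2) the set $A$ spans at most
$$2r^2|A|^2/N+r|A|\le3r|A|$$
edges of $\tau$.

Suppose instead that $|A|>N/r$. Identify both tiles with $X\cup Y$ through the middle coordinate, and extend $\sigma|_A$ to a permutation $\varphi$ of $X\cup Y$. If $e\ne e'$, the edges in question number at most $\operatorname{ov}(K_e,K_{e'})$. If $e=e'$, a vertex of $A$ leaves its fibre exactly when $\varphi$ moves it, so they number at most $\operatorname{sov}(K_e)$. In both cases there are at most $10N\le10r|A|$ of them, which proves the claim.

For a fixed $\tau$, each of its $2N$ vertices belongs to at most $\Lambda$ of the sets $A_{\tau,\tau'}$. Summing the claim, there are at most $20\Lambda rNT$ displaced edges.

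**Anchored edges.** Let $f(u,i,a)$ be the last coordinate of $\sigma(u,i,a)$ if this vertex stays in its fibre, and $0$ otherwise. Define $g(w,j,x)$ likewise. Fix a tile $H_{e,a}$ with $e=uw$. For $y\in M$, set
$$A_y=\{i\in X:\pi_ef(u,i,a)+b_e=y\},\qquad A'_y=\{j\in Y:g(w,j,\pi_ea)=y\}.$$
Every anchored edge of the tile lies in some $K_e[A_y\leftrightarrow A'_y]$. The sets $A_y$ partition $X$ and the sets $A'_y$ partition $Y$. By (G2), the tile thus contains at most $8r^2Np_{e,a}+2rN$ anchored edges, where
$$p_{e,a}=\frac1{N^2}\sum_y|A_y||A'_y|.$$

Now choose $i_u\in X$ and $j_w\in Y$ independently and uniformly, for all $u\in U$ and $w\in W$. The functions $(u,a)\mapsto f(u,i_u,a)$ and $(w,x)\mapsto g(w,j_w,x)$ are admissible in Definition 4. Their expected success probability is the average of $p_{e,a}$ over $(e,a)$. This average is therefore at most $\operatorname{val}^*(\Gamma)$.

Altogether, at most
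$$T\big(8r^2N\operatorname{val}^*(\Gamma)+2rN+20\Lambda rN\big)$$
edges are preserved. Dividing by $Tr^2N/2$ gives the result. ∎

### 3.2 Hardness of robust isomorphism and of testing

The following is our main application.

**Theorem 2.** *There is an absolute constant $C$ with the following property. For every $\delta\in(0,1/2]$ and every $\eta\in(0,1/2)$, the problem $\mathrm{GapIso}(1-\eta,\delta)$ is NP-hard, under deterministic polynomial-time reductions, on graphs of maximum degree at most $\delta^{-C}$.*

We prove it in Section 7.

**Remark 1.** The noise cannot be removed: for $\eta=0$ the problem is in P by [13]. The polynomial dependence of the degree on $\delta$ is also necessary. Indeed, by Vizing's theorem, two graphs of maximum degree $D$ with $m$ edges both contain matchings of size at least $m/(D+1)$. Aligning these gives $\operatorname{iso}\ge1/(D+1)$. We do not know the optimal exponent $C$.

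In the query model, the same gap holds unconditionally and without noise.

**Theorem 3.** *There is an absolute constant $C$ with the following property. For every $\delta\in(0,1/2]$ there is $c>0$ such that, for all large $n$, some $n$-vertex graph $H$ satisfies the following.*

1. *$H$ has at least $cn$ edges and maximum degree at most $\delta^{-C}$.*
2. *Suppose that a randomised algorithm knows $H$ and has query access to a graph $G$ with the same numbers of vertices and edges and the same degree bound. If it distinguishes $G\cong H$ from $\operatorname{iso}(H,G)\le\delta$ with probability at least $2/3$, then it makes at least $cn$ queries in the worst case.*

We prove it in Section 8.

## 4. Some consequences of our results

The proofs for this section are in Appendix D. First, a constant gap survives at the smallest interesting degree.

**Corollary 1.** *There is an absolute constant $\varepsilon_0>0$ such that the following hold.*

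1. *For every $\eta\in(0,\varepsilon_0)$, the problem $\mathrm{GapIso}(1-\eta,1-\varepsilon_0)$ is NP-hard on graphs of maximum degree $3$.*
2. *For every $d\ge3$ and every $\varepsilon\le\varepsilon_0/d$, testing isomorphism with degree bound $d$ and parameter $\varepsilon$ has query complexity $\Theta(n)$. This holds both for two unknown graphs and for the worst choice of one known graph.*

The second item settles the question of [6]. For $d\le2$, all graphs are hyperfinite and a constant number of queries suffices [15].

Without a degree bound, the gap becomes almost polynomial.

**Corollary 2.** *For every $\gamma\in(0,1)$ there is $\gamma'>0$ such that the following holds. Unless NP has bounded-error algorithms running in quasi-polynomial time, no polynomial-time algorithm solves*
$$\mathrm{GapIso}\Big(1-2^{-(\log n)^{\gamma'}},\ 2^{-(\log n)^{1-\gamma}}\Big)$$
*on $n$-vertex graphs.*

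## 5. The lifted value

To apply Theorem 1, we need games for which it is hard to distinguish large $\operatorname{val}$ from small $\operatorname{val}^*$. We start with a weak gap.

Let $\Phi$ be a system of $m$ linear equations over $\mathbb F_2$, each in three variables. We write $\operatorname{unsat}(\Phi)$ for the least fraction of equations violated by an assignment.

**Lemma 1.** *There are absolute constants $\Lambda_0\ge4$ and $c_0>0$, and a polynomial-time map from systems $\Phi$ to affine games $\Gamma$, with the following properties. We have $|L|=4$, $|M|=2$ and $\Lambda(\Gamma)\le\Lambda_0$, the base has $O(m)$ vertices and edges, and*
$$\operatorname{val}(\Gamma)\ge1-\operatorname{unsat}(\Phi),\qquad\operatorname{val}^*(\Gamma)\le1-c_0\operatorname{unsat}(\Phi).$$

Let $\Gamma^t$ be the game with sides $U^t,W^t$ and spaces $L^t,M^t$ whose edges are the $t$-tuples of edges of $B$. Maps and shifts are taken coordinatewise. The useful property of $\operatorname{val}^*$ is that lifting commutes with this product.

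**Lemma 2.** *We have $\Lambda(\Gamma^t)=\Lambda(\Gamma)^t$ and $\operatorname{val}(\Gamma^t)\ge1-t(1-\operatorname{val}(\Gamma))$. If $|L|=4$, $|M|=2$ and $\operatorname{val}^*(\Gamma)\le1-\theta$, then*
$$\operatorname{val}^*(\Gamma^t)\le\exp(-c_1\theta^3t)$$
*for an absolute constant $c_1>0$.*

Both lemmas are proved in Appendix A.

## 6. Self-overlap

### 6.1 Why the base itself must be rigid

A natural way to keep vertices in their fibres is to attach the same rigid graph to $H$ and $G$. However, the identity preserves all the added edges, so they cannot make up most of the graph if $\operatorname{iso}$ is to be small. The edges which encode the game must provide the rigidity themselves.

This is possible because the self-overlap of a sparse random graph does not grow with its degree [19]. A gadget has order $r^2N$ edges, of which only $O(N)$ can be imitated under a relabelling. Unlike [19], we do not need the sharp constant. We do need a very small failure probability, so that gadgets on about $\log J/\log\log J$ vertices can form a separated family of size $J$.

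### 6.2 Existence of gadgets

Let $K^\circ$ contain each pair in $X\times Y$ independently with probability $r^2/N$. Let $K$ be obtained from $K^\circ$ by deleting every edge that has an endpoint of degree greater than $2r^2$.

**Lemma 3.** *There is $r_0$ such that the following hold for all integers $r\ge r_0$ and $N\ge r^{40}$.*

1. *$K$ is an $(r,N)$-gadget with probability at least $1-\exp(-r/2)$.*
2. *For every fixed graph $K'$ on $X\cup Y$ with at most $2r^2N$ edges, $\mathbb P(\operatorname{ov}(K,K')>10N)\le N^{-N/2}$.*

The proof is in Appendix B. It has the following deterministic consequence.

**Lemma 4.** *Fix $r\ge r_0$. Given $J$, one can compute an integer $N$ and a separated family of $J$ $(r,N)$-gadgets in time polynomial in $J$.*

*Proof.* Let $N$ be the least integer with $N\ge r^{40}$ and $N^{N/2}\ge2J$. By minimality, $N^N=O_r(J^4)$.

Suppose that fewer than $J$ gadgets have been chosen. By Lemma 3, the random graph $K$ can be added to the family with probability at least $1-\exp(-r/2)-JN^{-N/2}>0$. So a suitable next gadget exists.

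We find it by exhaustive search. There are at most $(N+1)^{2r^2N}$ candidates satisfying the degree bound. Each is checked by running through $4^N$ pairs of subsets, and through $(2N)!$ permutations for itself and for each earlier gadget. For fixed $r$, all these numbers are polynomial in $J$. ∎

## 7. Proof of Theorem 2

We use the following result.

**Theorem (Håstad [10]).** *For every $\eta'\in(0,1/4)$, it is NP-hard to distinguish systems with $\operatorname{unsat}(\Phi)\le\eta'$ from systems with $\operatorname{unsat}(\Phi)\ge1/2-\eta'$.*

Let $t$ be the least positive integer such that $\exp(-c_1(c_0/4)^3t)\le\delta/32$. Then $t=O(\log(1/\delta))$. Set
$$r=\max\big(r_0,\lceil100\Lambda_0^t/\delta\rceil\big),\qquad\eta'=\frac{\eta}{4t}.$$

Given $\Phi$, build the game $\Gamma$ of Lemma 1 and its power $\Gamma^t$. Use Lemma 4 to compute a separated family of gadgets indexed by the edges of $\Gamma^t$. Output the lifts $H,G$ of $\Gamma^t[K]$.

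For fixed $\delta$, this takes deterministic polynomial time. The maximum degree is at most $2r^2\Lambda_0^t$. This is at most $\delta^{-C}$ for an absolute constant $C$, and does not depend on $\eta$.

If $\operatorname{unsat}(\Phi)\le\eta'$, then $\operatorname{val}(\Gamma^t)\ge1-t\eta'$ by Lemmas 1 and 2. Theorem 1 gives
$$\operatorname{iso}(H,G)\ge1-4t\eta'=1-\eta.$$

If $\operatorname{unsat}(\Phi)\ge1/2-\eta'\ge1/4$, then $\operatorname{val}^*(\Gamma^t)\le\delta/32$ by the same lemmas. Theorem 1 gives
$$\operatorname{iso}(H,G)\le\frac\delta2+\frac{44\,\delta}{100}\le\delta.\qquad∎$$

## 8. Proof of Theorem 3

Products and growing gadgets would lose the linear dependence on $n$. We therefore use a base which is random as a whole, and apply the same division into displaced and anchored edges.

Let $\ell=\lceil3/\delta\rceil$ and $\varepsilon=1/(4\ell)$. Let $q$ be a power of two with $2\ell^4\le q<4\ell^4$, and let $\Delta=128\ell^3q^2$. Fix distinct $t_1,\dots,t_\ell\in\mathbb F_q$, and set
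$$L=\mathbb F_q^2,\qquad M=\mathbb F_q,\qquad\pi_i(a_1,a_2)=a_1+a_2t_i.$$
For $i\ne j$, the map $(\pi_i,\pi_j):L\to M^2$ is a bijection.

Let $s$ be a large integer, and let $W=[\ell]\times[s]$ be a set of *variables*. Each $u\in U$ will be a *constraint*, adjacent in $B$ to one variable $w_{u,i}\in\{i\}\times[s]$ for each $i\in[\ell]$. This edge carries the map $\pi_i$ and a shift $b_{u,i}$. We write $b_u=(b_{u,i})_{i\in[\ell]}$.

Call a relation $R$ on $W$ **thin** if all its in-degrees and out-degrees are at most $q$. A constraint $u$ is **$R$-confusable** if one of the following holds:

- two distinct variables of $u$ are related by $R$;
- there are a constraint $u'\ne u$, distinct variables $w,w'$ of $u$, and distinct variables $z,z'$ of $u'$, such that $wRz$ and $w'Rz'$.

**Lemma 5.** *There is $c_2=c_2(\delta)>0$ such that, for all large $s$, some base $B$ has the following properties.*

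- **(B1)** *$\Delta s/2\le|U|\le\Delta s$, and every variable has degree at most $2\Delta$.*
- **(B2)** *Every non-empty set of at most $c_2s$ constraints contains one that shares at most two of its variables with the others.*
- **(B3)** *For every thin relation $R$, at most $2\varepsilon|U|$ constraints are $R$-confusable.*

Property (B3) is the self-overlap bound for this base.

Given $g:W\times M\to M$, call $(u,a)\in U\times L$ **$g$-exceptional** if there is $a'\in L$ such that
$$g(w_{u,i},\pi_ia)=\pi_ia'+b_{u,i}\quad\text{for at least three values of }i.$$

**Lemma 6.** *Fix a base as in Lemma 5, and let the shifts be independent and uniform. With probability $1-o(1)$, for every $g$, at most $\varepsilon|U|q^2$ vertices are $g$-exceptional.*

Both lemmas are proved in Appendix C.

Fix such a base, and let $H,G$ be the lifts. The graph $H$ does not depend on the shifts. It has at most $(\Delta q^2+\ell q)s$ vertices, $\ell|U|q^2$ edges, and maximum degree at most $2\Delta q^2\le\delta^{-C}$. Given $n$, take $s=\lfloor n/(\Delta q^2+\ell q)\rfloor$. At the end of the argument we pad both graphs with isolated vertices, so that they have exactly $n$ vertices.

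### 8.1 Uniform shifts give a distant graph

Assume the event of Lemma 6, and fix a bijection $\sigma$. Declare $wRz$ if $\sigma$ sends some vertex in the fibre of $w$ to the fibre of $z$. These fibres have size $q$, so $R$ is thin. Set $g(w,x)=y$ if $\sigma(w,x)=(w,y)$, and $g(w,x)=0$ if $(w,x)$ leaves its fibre.

Call $(u,a)\in U\times L$ *bad* if $u$ is $R$-confusable, or $(u,a)$ is $g$-exceptional, or $\sigma(u,a)\in W\times M$. The number of bad vertices is at most
$$2\varepsilon|U|q^2+\varepsilon|U|q^2+\ell sq\le4\varepsilon|U|q^2.$$

Suppose that $(u,a)$ is not bad, and write $\sigma(u,a)=(u',a')$.

- If $u'\ne u$, at most one edge at $(u,a)$ is preserved. Indeed, two preserved edges would lie over distinct variables of $u$, and their images over distinct variables of $u'$. This would make $u$ confusable.
- If $u'=u$, a preserved edge over $w_{u,i}$ must be sent to the edge over $w_{u,i}$, since $u$ is not confusable. Hence $g(w_{u,i},\pi_ia)=\pi_ia'+b_{u,i}$. As $(u,a)$ is not exceptional, at most two edges are preserved.

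Every edge has exactly one endpoint in $U\times L$, and these vertices have degree $\ell$. Therefore
$$\operatorname{iso}(H,G)\le\frac2\ell+4\varepsilon=\frac3\ell\le\delta.$$

### 8.2 Planted shifts look uniform

Choose a uniformly random labelling $(\alpha,\xi)$, and set $b_{u,i}=\pi_i\alpha_u+\xi_{w_{u,i}}$. Every edge is then satisfied, so $G\cong H$ by Proposition 1.

We claim that $(b_u)_{u\in S}$ is uniform whenever $|S|\le c_2s$. By (B2), some $u\in S$ shares at most two variables with the rest of $S$. Condition on all labels except $\alpha_u$ and the labels of the unshared variables of $u$. This fixes $b_{u'}$ for every $u'\in S\setminus\{u\}$.

The coordinates of $b_u$ at the shared variables are jointly uniform, because any two of the maps $\pi_i$ form a bijection. Given $\alpha_u$, the remaining coordinates are independent and uniform, because each contains its own label $\xi_w$. Thus $b_u$ is uniform and independent of the other $b_{u'}$. The claim follows by induction on $|S|$.

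Order the neighbours of $(u,a)$ by the index $i$. Order the neighbours $(u,(a_1,a_2))$ of $(w,x)$ by the pair $(u,a_2)$. With these adjacency lists, each query is answered by reading at most one vector $b_u$, and the query itself determines $u$.

A deterministic algorithm with at most $c_2s$ queries is therefore simulated by a decision tree in which each leaf fixes at most $c_2s$ of the vectors $b_u$. By the claim, each leaf has the same probability under planted and uniform shifts. Averaging over internal randomness, any randomised algorithm with this many queries accepts with the same probability in both cases.

A correct algorithm would accept with probability at least $2/3$ under planted shifts, and at most $1/3+o(1)$ under uniform shifts. This is a contradiction. Since $s=\Theta(n)$, the theorem follows. ∎

## Appendix A. Proofs of the properties of the lifted value

*Proof of Lemma 1.* We use the degree reduction of Papadimitriou and Yannakakis [17]. It relies on the following standard form of explicit expanders. There is a constant $d_0$ such that, for every $j$, one can construct in polynomial time a loopless multigraph on $j$ vertices with maximum degree at most $d_0$, in which every set $S$ with $|S|\le j/2$ has at least $|S|$ outgoing edges.

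Let $W$ be the set of the $3m$ occurrences of variables in $\Phi$. Place such an expander on the occurrences of each variable. Take $L=\mathbb F_2^2$ and $M=\mathbb F_2$. The set $U$ has two kinds of vertices.

- Each equation, with right-hand side $\beta$, is joined to its three occurrences. The maps are $a_1$, $a_2$ and $a_1+a_2$, and the shifts are $0$, $0$ and $\beta$.
- Each expander edge is joined to its two endpoints, with map $a_1$ and shift $0$ on both.

The base is simple, has bounded degree, and satisfies $3m\le|B|\le3m(1+d_0)$.

Given $\xi$, a vertex of $U$ has a label satisfying all its edges exactly when the corresponding equation or equality holds. At an equation vertex, two edges can always be satisfied. An optimal assignment of $\Phi$ therefore gives $\operatorname{val}(\Gamma)\ge1-\operatorname{unsat}(\Phi)$.

Conversely, take any labelling. Assign to each variable the majority value of its occurrences, and let $k$ be the number of occurrences that disagree with this assignment. By expansion, at least $k$ equalities fail. At least $m\operatorname{unsat}(\Phi)-k$ equations are violated by the majority assignment and contain no disagreeing occurrence, so they also fail. Hence at least $m\operatorname{unsat}(\Phi)$ edges of $B$ are violated.

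In Definition 4, we have $a=0$ with probability $1/4$. On this event, the test checks an edge of $B$ under the labelling $\alpha_u=f(u,0)$, $\xi_w=g(w,0)$. Thus
$$\operatorname{val}^*(\Gamma)\le1-\frac{\operatorname{unsat}(\Phi)}{12(1+d_0)}.\qquad∎$$

*Proof of Lemma 2.* The formula for $\Lambda$ is immediate. The bound on $\operatorname{val}$ follows by using an optimal labelling in every coordinate.

The quantity $\operatorname{val}^*(\Gamma)$ is the value of a two-prover one-round game. The questions are $(u,a)$ and $(w,\pi_ea)$, and the answers lie in $L$ and $M$. Since $B$ is simple, the questions determine $e$, so the test depends only on the questions and answers.

For $\Gamma^t$, the $t$ coordinates of $(e,a)$ are independent, and the test succeeds exactly when it succeeds in every coordinate. So $\operatorname{val}^*(\Gamma^t)$ is the value of the $t$-fold parallel repetition of this game.

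We apply Raz's theorem [18], in the form given by Holenstein [11]: if a game with answer sets of bounded size has value at most $1-\theta$, then its $t$-fold repetition has value at most $\exp(-c_1\theta^3t)$, where $c_1>0$ depends only on that size bound. ∎

## Appendix B. Proof of Lemma 3

Set $k=r^2$. Property (G2) and upper bounds on $\operatorname{sov}$ and $\operatorname{ov}$ survive edge deletion, so we check them for $K^\circ$.

**(G1).** The degree bound holds by construction. By Chernoff's inequality, $\mathbb P(|K^\circ|<3kN/4)\le\exp(-kN/32)$. A given endpoint of an edge has at least $2k$ further neighbours with probability at most $\exp(-k/3)$. The expected number of deleted edges is thus at most $2kN\exp(-k/3)$. By Markov's inequality, more than $kN/4$ edges are deleted with probability at most $8\exp(-k/3)$.

**(G2).** Fix non-empty sets $A,A'$, and let $j=\max(|A|,|A'|)$. The number of edges between them is binomial, with mean $\mu=k|A||A'|/N\le r^2j^2/N$. Let $x=8\mu+r(|A|+|A'|)$. The probability of at least $x$ edges is at most $(\mathrm e\mu/x)^x$. We have $x\ge rj$, and
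$$\frac{\mathrm e\mu}{x}\le\min\Big(\frac1{\mathrm e},\frac{\mathrm erj}{N}\Big).$$
The probability is therefore at most $(\mathrm erj/N)^{3j}\exp(-(r-3)j)$.

There are at most $(\mathrm eN/j)^{2j}$ pairs $(A,A')$ for each $j$. So (G2) fails with probability at most
$$\sum_{j\ge1}\big(\mathrm e^8r^3\exp(-r)\big)^j.$$

**(G3).** Fix $\varphi$. A pair $p$ with $\varphi(p)=p$ that meets $\operatorname{Der}\varphi$ is a transposition of $\varphi$, and there are at most $N$ of these. If $\varphi$ witnesses $\operatorname{sov}(K^\circ)>10N$, then at least $9N$ edges $p\in K^\circ$ satisfy $\varphi(p)\in K^\circ$ and $\varphi(p)\ne p$.

Each couple $\{p,\varphi(p)\}$ meets the couples of at most two other edges. We can thus select $3N$ disjoint couples, which together contain $6N$ distinct edges of $K^\circ$. A union bound over $\varphi$ and over the selected edges $p$ bounds the failure probability by
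$$(2N)^{2N}\binom{N^2}{3N}\Big(\frac kN\Big)^{6N}\le\Big(\frac{3k^6}{N}\Big)^N\le N^{-N/2},$$
since $N\ge k^{20}$.

For large $r$, the failure probabilities of (G1), (G2) and (G3) sum to at most $\exp(-r/2)$. This proves the first item.

For the second item, if $\operatorname{ov}(K^\circ,K')\ge3N$, then $K^\circ$ contains $3N$ edges of $\varphi^{-1}(K')$ for some $\varphi$. This has probability at most
$$(2N)^{2N}\binom{2kN}{3N}\Big(\frac kN\Big)^{3N}\le\Big(\frac{24k^6}{N}\Big)^N\le N^{-N/2}.\qquad∎$$

## Appendix C. Additional proofs for Theorem 3

*Proof of Lemma 5.* Draw $m=\Delta s$ constraints, choosing all the $w_{u,i}$ independently and uniformly. Then delete every constraint containing a variable of degree greater than $2\Delta$.

**(B1).** A given constraint is deleted with probability at most $\ell\exp(-\Delta/3)\le1/20$. By Markov's inequality, (B1) holds with probability at least $9/10$.

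We prove the other two properties before deletion, with the bound $\varepsilon m$ in (B3). Given (B1), this suffices.

**(B2).** Suppose that each of $j$ given constraints shares at least three variables with the others. Reveal their $\ell j$ entries in order. A variable occurring $h\ge2$ times accounts for $h-1\ge h/2$ repetitions of an earlier entry, so at least $3j/2$ entries are repetitions.

Given the past, each entry is a repetition with probability at most $j/s$. The probability that such a set of size $j$ exists is therefore at most
$$\binom mj2^{\ell j}\Big(\frac js\Big)^{3j/2}\le\Big(\mathrm e\Delta2^\ell\sqrt{j/s}\Big)^j.$$
Choose $c_2$ so that $\mathrm e\Delta2^\ell\sqrt{c_2}\le1/10$. The sum over $1\le j\le c_2s$ is then at most $1/9$.

**(B3).** Fix a thin relation $R$, and suppose that at least $\varepsilon m$ constraints are confusable. For each one that is confusable only in the second way, choose a witness $u'$.

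Consider a uniformly random set $S$ of constraints. Each confusable constraint, with probability at least $1/4$, lies in $S$ and has no chosen witness in $S$. Hence some set $S$ contains at least $\varepsilon m/4$ constraints that are confusable either in the first way or through a witness outside $S$.

Now fix $S$, and condition on the constraints outside it. The constraints in $S$ are independent. Since $R$ is thin, each has the property just described with probability at most
$$\ell^2\frac qs+m\ell^4\frac{q^2}{s^2}=\frac\kappa s,$$
where $\kappa$ does not depend on $s$.

There are at most $(\ell s+1)^{q\ell s}$ thin relations. There are at most $4^m$ choices for $S$ and for the confusable constraints inside it. So (B3) fails with probability at most
$$(\ell s+1)^{q\ell s}\,4^m\,(\kappa/s)^{\varepsilon m/4}.$$
This tends to zero, because $\varepsilon m/4=8\ell^2q^2s\ge2q\ell s$.

The three failure probabilities sum to less than one for large $s$. ∎

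*Proof of Lemma 6.* Fix $g$, a vertex $(u,a)$ and three indices $i$. The three values $g(w_{u,i},\pi_ia)+b_{u,i}$ are jointly uniform in $\mathbb F_q^3$. Exactly $q^2$ triples are of the form $(\pi_ia')_i$. So $(u,a)$ is exceptional with probability at most $\binom\ell3/q\le\varepsilon/2$.

Let $Z_u\in[0,1]$ be the fraction of $a\in L$ for which $(u,a)$ is exceptional. The variables $Z_u$ are independent. By Hoeffding's inequality,
$$\mathbb P\Big(\sum_uZ_u>\varepsilon|U|\Big)\le\exp(-\varepsilon^2|U|/2)\le\exp(-2\ell q^2s).$$
There are $q^{\ell sq}\le\exp(\ell q^2s)$ functions $g$, and a union bound finishes the proof. ∎

## Appendix D. Proofs of results from Section 4

### Corollary 1

We turn the lifts $H,G$ of an affine game into graphs $H^\flat,G^\flat$ of maximum degree $3$. We describe $G^\flat$; the graph $H^\flat$ is the case of zero shifts.

Discard isolated base vertices, and order the edges of $B$. For each $e$, fix a linear projection $P_e$ of $L$ onto $\ker\pi_e$, and a basis of this kernel over $\mathbb F_2$. Note that $P_e$ maps each set $\pi_e^{-1}(y)$ bijectively onto $\ker\pi_e$.

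- Replace $(u,a)$ by a path $T_{(u,a)}$, with one vertex for each base edge at $u$.
- Replace $(w,x)$ by a tree $T_{(w,x)}$. It consists of a path with one vertex for each base edge $e$ at $w$, joined to the root of a complete binary tree whose leaves are indexed by $\ker\pi_e$. We call the latter the $e$-tree.
- For each $e=uw$ and $a\in L$, add a triangle. Join its first vertex to the vertex $e$ of $T_{(u,a)}$. Join its second vertex to the leaf $P_ea$ of the $e$-tree in $T_{(w,\pi_ea+b_e)}$.

The vertex set does not depend on the shifts, and $|G|\le|G^\flat|\le8|G|$. The added triangles are the only triangles. The trees $T_z$ are the components left after removing the vertices of all triangles.

**Lemma 7.** *If $H$ has maximum degree at most $D$, then*
$$\operatorname{val}(\Gamma)\le\operatorname{iso}(H^\flat,G^\flat)\le1-\frac{1-\operatorname{iso}(H,G)}{320D}.$$

*Proof.* Given a labelling, move the trees $T_z$ according to the translation of Proposition 1, and send the triangle $(e,a)$ to $(e,a+\alpha_u)$. On each $e$-tree, apply the automorphism which adds $P_e\alpha_u$ to the leaves. The only edges that can be lost are those joining a triangle $(e,a)$ to its leaf, for violated $e$. This proves the first inequality.

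For the second, suppose that $\sigma$ preserves all but $j$ edges of $H^\flat$. Call a vertex *damaged* if $\sigma$ does not send its neighbourhood onto the neighbourhood of its image. There are at most $4j$ damaged vertices.

Call $z\in V(H)$ *intact* if no damaged vertex is within distance $2$ of $T_z$. A ball of radius $2$ has at most $10$ vertices, so all but at most $40j$ vertices $z$ are intact.

Let $z$ be intact. A vertex within distance $1$ of $T_z$ lies in a triangle if and only if its image does. Hence $\sigma(T_z)$ is connected, avoids all triangles, and has only triangle vertices as outside neighbours. It is therefore a tree $T_{z'}$ of $G^\flat$.

The map $z\mapsto z'$ is injective. If two intact vertices are adjacent in $H$, the triangle between their trees is sent to a triangle between the image trees, so their images are adjacent in $G$. Extending this map to a bijection, we obtain
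$$1-\operatorname{iso}(H,G)\le\frac{40Dj}{|H|}\le\frac{320Dj}{|H^\flat|}.\qquad∎$$

For the first item of the corollary, apply Lemma 7 to the games of Section 7 with $\delta=1/2$. Their degree bound is an absolute constant. In the positive case, the blown-up game has value at least $1-\eta$, as shown in the proof of Theorem 1.

For the second item, apply Lemma 7 to the games of Section 8 with $\delta=1/2$. The graphs have $\Theta(s)$ vertices and edges, and we pad them as before. Planted shifts give $G^\flat\cong H^\flat$. With probability $1-o(1)$, uniform shifts give a graph that differs from every copy of $H^\flat$ in $\Omega(n)$ edges, with an absolute implied constant.

Each entry of an adjacency list of $G^\flat$ depends on at most one shift, which the query determines. The argument of Section 8.2 therefore gives an $\Omega(n)$ lower bound, even when $H^\flat$ is known. Reading the whole input gives the matching upper bound. ∎

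### Corollary 2

We use the following result.

**Theorem (Khot and Ponnuswami [12]).** *There are $c>0$ and a quasi-polynomial-time reduction from 3SAT to systems $\Phi$ of $m$ three-variable equations over $\mathbb F_2$ with the following property. If the formula is satisfiable, then $\operatorname{unsat}(\Phi)\le2^{-c\sqrt{\log m}}$. Otherwise, $\operatorname{unsat}(\Phi)\ge c(\log m)^{-3}$.*

Write $\lambda=\log m$, and fix an integer $h$ with $(h+1)\gamma>11$. Set
$$t=\lceil\lambda^h\rceil,\qquad\delta=2^{-\lambda^{h-10}},\qquad r=\lceil100\Lambda_0^t/\delta\rceil,\qquad N=r^{40}.$$

Build $\Gamma^t$ as before. It has $J=2^{O(\lambda^{h+1})}$ edges. Sample one graph for each edge, independently, from the law in Lemma 3. Since $r\ge4^t$, these graphs fail to form a separated family of gadgets with probability at most
$$J\exp(-r/2)+J^2N^{-N/2}=o(1).$$
The lifts of $\Gamma^t[K]$ have $n\le2^{O(\lambda^{h+1})}$ vertices, and are built in quasi-polynomial time.

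If the formula is unsatisfiable, Lemmas 1 and 2 give $\operatorname{val}^*(\Gamma^t)\le\exp(-\Omega(\lambda^{h-9}))\le\delta/32$ for large $m$. By Theorem 1 and the choice of $h$,
$$\operatorname{iso}(H,G)\le\delta\le2^{-(\log n)^{1-\gamma}}.$$

If it is satisfiable, the same results give
$$1-\operatorname{iso}(H,G)\le4t\,2^{-c\sqrt\lambda}\le2^{-(\log n)^{\gamma'}},\qquad\gamma'=\frac1{3(h+1)}.$$
A polynomial-time algorithm for this gap would thus decide 3SAT with bounded error in quasi-polynomial time. ∎
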